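\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbb{I}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\prox}{prox}
\DeclareMathOperator{\polylog}{polylog}

\title{Leaving the Central Path:\\
M-Matrix Quadratic Optimization in Polylogarithmic Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

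\begin{abstract}
We consider minimizing $\frac12x^\top Ax-b^\top x$ over $x\ge0$, where $A$ is a symmetric $n\times n$ M-matrix. Vladu (STOC 2025) solved this problem with $\tO(n^{1/3})$ interior point iterations. We solve it with $O(\log^4n\cdot\log(n/\eps))$ iterations of a different method, in nearly linear work and polylogarithmic depth. The same bounds hold for $\ell_2$ flow diffusion, for box constraints, and for separable convex piecewise quadratic costs. The main tool is a spectral form of probabilistic tree embedding: the inverse of a diagonally dominant M-matrix is dominated by the inverse Laplacian of a random tree, whose expectation is larger only by a factor $O(\log^4n)$. We also show that a change of method is necessary. Following the central path within a two-sided neighborhood of constant width takes $\Omega(n^{1/3})$ steps, even for an M-matrix with bounded condition number.
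\end{abstract}

\section{Introduction}

Interior point methods (IPMs) reduce a constrained convex problem to a sequence of linear systems. When the systems are Laplacian, each can be solved in nearly linear work and polylogarithmic depth \cite{PS14,SZ23}, so the length of the sequence governs the parallel complexity. The general theory \cite{NN94} bounds this length by $\tO(\sqrt n)$. Vladu \cite{Vla25} lowered the bound to $\tO(n^{1/3})$ for two problems on symmetric \emph{M-matrices}, that is, positive definite matrices with non-positive off-diagonal entries. One is matrix scaling, which asks for a positive diagonal $X$ with $XAX1=1$. The other is the subject of this paper.

\paragraph{Quadratic Optimization (\texttt{QO}).}
\begin{itemize}
\item \textbf{Input:} A symmetric M-matrix $A\in\R^{n\times n}$ with $m$ nonzero entries, and $b\in\R^n$.
\item \textbf{Output:} An approximate minimizer of $f(x)=\frac12x^\top Ax-b^\top x$ over $x\ge0$.
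\end{itemize}

When $A$ is a graph Laplacian, this is the dual of the $\ell_2$ flow diffusion problem of Fountoulakis, Wang and Yang \cite{FWY20}. Chen, Peng and Wang \cite{CPW21} solve that problem in nearly linear time, and \texttt{QO} reduces to it by a diagonal rescaling. Their algorithm makes a long sequence of dependent recursive calls, and no low-depth implementation is known. The IPM of \cite{Vla25} has depth $\tO(n^{1/3})$, but spends $\tO(n^{1/3}m)$ work.

Liu, Sidford and Tu \cite{LST26} recently settled the scaling problem with an IPM that takes polylogarithmically many iterations. They use the freedom to choose a non-negative linear term in the barrier objective. As they point out, this fails for \texttt{QO}, where $b$ is part of the input. Recent progress on more general complementarity problems \cite{MVV26} improves the dependence on the handicap of the matrix, and does not go below $\sqrt n$ iterations. To our knowledge, the bounds of \cite{CPW21} and \cite{Vla25} have remained the best for \texttt{QO}.

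We show that \texttt{QO} can be solved with the work and depth of a linear system in $A$, up to polylogarithmic factors. Our method applies to the following more general problem. Call a symmetric matrix with positive diagonal \emph{admissible} if it becomes an M-matrix when every off-diagonal entry $A_{ij}$ is replaced by $-|A_{ij}|$. Let $\kappa$ be the condition number of that M-matrix. Symmetric M-matrices are admissible, and so are symmetric strictly diagonally dominant matrices with positive diagonal.

\paragraph{Separable Optimization (\texttt{SO}).}
\begin{itemize}
\item \textbf{Input:} An admissible matrix $A$ with $m$ nonzero entries, a function $h(x)=\sum_ih_i(x_i)$, and a point $x_0$ with $h(x_0)<\infty$. Each $h_i$ is convex, continuous and piecewise quadratic on a closed interval, and is $+\infty$ outside it. The total number of pieces is $k\ge n$.
\item \textbf{Output:} An approximate minimizer of $f(x)=\frac12x^\top Ax+h(x)$.
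\end{itemize}

Here upper bounds on the variables are allowed as well as lower bounds. The vertex costs in \cite{CPW21} must have a concave derivative, which excludes upper bounds. Almost-linear sequential time for such problems can be obtained from convex-cost flow algorithms \cite{CKL22}.

\subsection{Our Results}

We count arithmetic operations on real numbers in the PRAM model. We write $f^*=\min f$, and $\tO$ hides factors polylogarithmic in $m+k$ only. ``With high probability'' means with probability at least $1-n^{-c}$ for any chosen constant $c$. Throughout, $\eps\in(0,1/2]$.

\begin{thm}\label{thm:qo}
There is a randomized algorithm for \texttt{QO} that with high probability returns $x\ge0$ with $f(x)-f^*\le\eps|f^*|$. After rescaling $A$, it performs $O(\log^4n\cdot\log(n/\eps))$ iterations, each of work $\tO(m)$ and depth $\tO(1)$. In total it takes
\[
\tO\big(m(\log^2\kappa+\log\tfrac1\eps)\big)\text{ work}\qquad\text{and}\qquad\tO\big(\log^2\kappa+\log\tfrac1\eps\big)\text{ depth.}
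\]
If $A$ is diagonally dominant, the terms $\log^2\kappa$ can be dropped.
\end{thm}

Since $|f^*|\le\|b\|_2^2/(2\lambda_{\min}(A))$, this also gives the additive guarantee of \cite{Vla25}, with a factor $n^{1/3}$ removed from both the work and the depth. Theorem~\ref{thm:qo} is the case $x_0=0$, $k=n$ of the next result.

\begin{thm}\label{thm:so}
There is a randomized algorithm for \texttt{SO} that with high probability returns $x$ with $f(x)-f^*\le\eps(f(x_0)-f^*)$. After rescaling $A$, it performs $O(\log^4n\cdot\log(n/\eps))$ iterations, each of work $\tO(m+k)$ and depth $\tO(1)$. The rescaling takes $\tO(m\log^2\kappa)$ work and $\tO(\log^2\kappa)$ depth, and is not needed if $A$ is diagonally dominant.
\end{thm}

\begin{cor}[flow diffusion]\label{cor:flow}
Let $L$ be the Laplacian of a connected weighted graph with $m$ edges, and let $1^\top b\le0$. With high probability, $\frac12x^\top Lx-b^\top x$ can be minimized over $x\ge0$ to relative error $\eps$ in $\tO(m\log\frac1\eps)$ work and $\tO(\log\frac1\eps)$ depth.
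\end{cor}

Section~\ref{sec:ext} extends Theorem~\ref{thm:so} to Lipschitz convex costs given by evaluation oracles.

These results rest on a structural theorem. We call a diagonally dominant symmetric M-matrix an \emph{SDDM matrix}. Consider a rooted forest whose leaves are $1,\dots,n$, with a weight $\rho_z\ge0$ on each node $z$, and with positive weights on the leaves. Let $S_z$ be the set of leaves below $z$. The associated \emph{forest matrix} is
\[
N=\sum_z\rho_z\,1_{S_z}1_{S_z}^\top\succ0 .
\]
If we join each node $z$ to its parent by a resistor $\rho_z$, treating the ground as the parent of every root, then $N$ is the inverse of the grounded Laplacian of this tree, restricted to the leaves.

\begin{thm}[spectral tree embedding]\label{thm:tree}
There is an algorithm \textsc{SampleForest} with $\tO(m)$ work and $\tO(1)$ depth which, given an SDDM matrix $A$, returns a forest matrix $N$ of height $O(\log^4n)$ with the following property. There is an event $\cE$, which holds with high probability, such that
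\[
N\succeq A^{-1}\ \text{ on }\cE,\qquad\text{and}\qquad\E[N\,\ind_\cE]\preceq\alpha A^{-1},\qquad\text{where }\alpha=O(\log^4n).
\]
\end{thm}

Tested on the vectors $e_u-e_v$, this says that the effective resistance metric embeds into random trees, as every metric does \cite{Bar96,FRT04}. The point is that it holds for the electrical energy of \emph{every} demand. In this sense it is an $\ell_2$ counterpart of those embeddings and of R\"acke's trees \cite{Rac08}. We are not aware of an earlier statement of this kind.

Our optimization method is a proximal gradient method that draws a fresh forest at every step. It uses a routine \textsc{ForestSolve}$(N,a)$, which returns a pair $(x,s)$ with
\begin{equation}\label{eq:pair}
x=a+Ns\qquad\text{and}\qquad-s\in\partial h(x).
\end{equation}
Algorithm~\ref{alg:epoch} shows one epoch, in coordinates where the current point is the origin. The parameters $J$, $\zeta$ and $\Lambda$ are set in Section~\ref{sec:epoch}.

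\begin{algorithm}[ht]
\caption{One epoch, for an SDDM matrix $A$ and $h(0)=0$.}\label{alg:epoch}
\begin{algorithmic}[1]
\State $s\gets0$, $y\gets0$
\For{$j=1,\dots,J$}
\State $N\gets\textsc{SampleForest}(A)$
\State $(\,\cdot\,,s)\gets\textsc{ForestSolve}(N,\,y-Ns)$\Comment{Step on the dual problem.}
\State Compute $y$ with $\|y-A^{-1}s\|_A\le\zeta\|A^{-1}s\|_A$.\Comment{One Laplacian solve.}
\EndFor
\State $\bar N\gets\textsc{SampleForest}(A)/\Lambda$
\State $(x,\,\cdot\,)\gets\textsc{ForestSolve}(\bar N,\,y-\bar NAy)$\Comment{Recover a feasible point.}
\State \Return whichever of $x$ and $0$ has the smaller value of $f$
\end{algorithmic}
\end{algorithm}

This is not an IPM, and our last result explains why. Vladu \cite{Vla25} asked whether his bound can be matched by a lower bound for a natural class of IPMs. For an instance of \texttt{QO}, write $s=Ax-b$. The central path consists of the points $x>0$ at which all products $x_is_i$ equal some $\mu>0$, and $x^\top s$ is the duality gap. For $\Gamma\ge1$, define the neighborhood
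\[
\cN_\Gamma=\big\{x>0:\ s>0,\ \max_ix_is_i\le\Gamma\min_ix_is_i\big\}.
\]

\begin{thm}\label{thm:lb}
For every $\Gamma\ge1$ and $n\ge1152\,\Gamma$, there is an instance of \texttt{QO} with $m<3n$, $\kappa<14$ and $\|b\|_\infty\le n^{1/3}$ that has the following property. Every polygonal curve in $\cN_\Gamma$ from a point with gap at least $n$ to a point with gap at most $n/(10^4\Gamma)$ has more than $(n/(1152\,\Gamma))^{1/3}$ segments.
\end{thm}

So the exponent $1/3$ is optimal for all methods whose steps stay in $\cN_\Gamma$ with constant $\Gamma$, however they choose their directions and step lengths. The IPM of \cite{Vla25} is of this type.

\subsection{Notation and Overview of the Method}

For $B\succeq0$ we write $\|x\|_B^2=x^\top Bx$. Suppose $A$ is SDDM, and put $G=A^{-1}$. The dual of \texttt{QO} is
\[
\min_{s\ge b}\ \tfrac12s^\top Gs ,
\]
and its gradient $Gs$ costs one Laplacian solve. If $N\succeq G$, we may safely replace $G$ by $N$ in the second-order term of the objective. When $N$ is a shallow forest matrix, the resulting problem can be solved exactly by dynamic programming, with all its constraints. To guarantee progress, $N$ has to be comparable to $G$ only in the direction from the current point to the optimum. We do not know this direction, but it is determined before $N$ is sampled. Hence $\E N\preceq\alpha G$ is enough to remove about a $1/\alpha$ fraction of the error in expectation.

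It remains to find $N$. View $A$ as a weighted graph with an extra ground vertex, and place a particle at every other vertex. Particles move at random, merge when they occupy the same vertex, and disappear at the ground. The history of the merges is our forest. The essential choice is that particles walk on the \emph{Schur complement} $B$ of $A$ onto the occupied vertices.

To see why, let $d_v$ be the total charge of the particles at $v$, so that $\|d\|_G^2$ is the energy of the configuration. Let $w_{uv}$ be the edge weights of $B$, let $R$ denote effective resistance, and put $\tau_v=\sum_uw_{uv}R(u,v)$. Move the charge at $v$ to a neighbor $u$ chosen with probability $w_{uv}/B_{vv}$. The expected change in energy is exactly
\begin{equation}\label{eq:key}
\E\big[-2d_v\,d^\top G(e_v-e_u)+d_v^2R(u,v)\big]=\frac{d_v^2}{B_{vv}}\,(\tau_v-2).
\end{equation}
By Foster's theorem \cite{Fos49}, the average of the $\tau_v$ is at most $2$. So there is always a vertex whose move does not increase the expected energy, \emph{whatever the charges are}. We show that many such moves can be made at once, so that all particles reach the ground in polylogarithmically many rounds while the expected energy grows by a constant factor. This gives the upper bound on $\E N$. The lower bound on $N$ follows from matrix concentration.

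Several ingredients come from earlier work. Tree-like preconditioners with piecewise quadratic vertex costs are used for flow diffusion in \cite{CPW21}. Preconditioners that are good only in expectation appear in \cite{CKPPR14}. Randomized elimination analyzed by matrix martingales is due to Kyng and Sachdeva \cite{KS16}, and random walks are used to move demands onto the terminals of a Schur complement in \cite{DGGP19}. The quantity $1-\tau_v/2$ is the resistance curvature of Devriendt and Lambiotte \cite{DL22}.

\section{Preliminaries}

We assume that $n$ exceeds a sufficiently large constant, adding dummy coordinates if necessary. Vectors and matrices indexed by a subset of $[n]$ are padded with zeros when needed. For a vector $d$ we write $d(S)=\sum_{i\in S}d_i$.

\subsection{M-matrices and Electrical Networks}

The index $0$ denotes the ground, and we set $e_0=0$. An SDDM matrix $B$ indexed by $U\subseteq[n]$ defines a connected graph on $U\cup\{0\}$, with weights $w_{uv}=-B_{uv}$ for distinct $u,v\in U$ and $w_{0v}=w_{v0}=(B1)_v$. Sums over $u$ below range over $(U\cup\{0\})\setminus\{v\}$. We use the following standard facts.

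\begin{fact}\label{fact:basic}
Let $B$ be as above, let $A\in\R^{n\times n}$ be SDDM, and let $G=A^{-1}$.
\begin{enumerate}
\item $B=\sum_{\{u,v\}}w_{uv}(e_v-e_u)(e_v-e_u)^\top\preceq2\diag(B)$. For $v\in U$ we have $B_{vv}=\sum_uw_{uv}$ and $Be_v=\sum_uw_{uv}(e_v-e_u)$.
\item The Schur complement $A_U=(G_{UU})^{-1}$ is SDDM and satisfies $A_U\preceq A$. For vectors $d,y$ supported on $U$ we have $\|d\|_G=\|d\|_{A_U^{-1}}$ and $d^\top GA_Uy=d^\top y$.
\item The inverse of a symmetric M-matrix is entrywise non-negative, with positive diagonal.
\end{enumerate}
\end{fact}

The effective resistance between $u,v\in\{0,\dots,n\}$ is $R(u,v)=\|e_u-e_v\|_G^2$.

\subsection{Parallel Primitives and Matrix Concentration}

The next two statements are proved in \cite{SZ23} for Laplacians. They pass to SDDM matrices by adding the ground vertex, and keeping it as a terminal in the second statement. A sequential version of the second appears in \cite{DKPRS17}.

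\begin{thm}[{\cite[Theorem 1.1 and Section 7]{SZ23}}]\label{thm:sz}
Let $A\in\R^{n\times n}$ be SDDM with $m$ nonzero entries. The following can be computed with high probability.
\begin{enumerate}
\item Given $s$ and $\zeta\in(0,1/2)$, a vector $y$ with $\|y-Gs\|_A\le\zeta\|s\|_G$, in $\tO(m\log\frac1\zeta)$ work and $\tO(\log\frac1\zeta)$ depth.
\item Given a nonempty $U\subseteq[n]$ and $1/\polylog n\le\beta<1/2$, an SDDM matrix $B$ on $U$ with $\tO(m)$ nonzero entries and $(1-\beta)A_U\preceq B\preceq(1+\beta)A_U$, in $\tO(m)$ work and $\tO(1)$ depth.
\end{enumerate}
\end{thm}

We stop any call that exceeds its time bound, and count this as a failure. The following two lemmas are due to Spielman and Srivastava \cite{SS11} and to Ahmadinejad, Jambulapati, Saberi and Sidford \cite{AJSS19}, respectively. Appendix~\ref{app} proves them in the form we need.

\begin{lem}[resistance estimates]\label{lem:res}
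Let $A$ be SDDM and $1/\polylog n\le\beta<1/2$. In $\tO(m)$ work and $\tO(1)$ depth one can build a symmetric function $r$, which can be evaluated in $\tO(1)$ work, such that with high probability $R(u,v)\le r(u,v)\le(1+\beta)R(u,v)$ for all $u,v\in\{0,\dots,n\}$.
\end{lem}

\begin{lem}[rescaling]\label{lem:scale}
Given a symmetric M-matrix $A$ with condition number $\kappa$, one can find $v>0$ with $Av>0$, with high probability, in $\tO(m\log^2\kappa)$ work and $\tO(\log^2\kappa)$ depth. For such $v$, the matrix $\diag(v)A\diag(v)$ is SDDM.
\end{lem}

Finally, we need a consequence of Lieb's concavity theorem.

\begin{fact}[{\cite[Corollary 3.3]{Tro12}}, applied repeatedly]\label{fact:lieb}
If $Y$ is a fixed symmetric matrix and $X_1,\dots,X_j$ are independent random symmetric matrices, then
\[
\E\tr\exp\Big(Y+\sum_iX_i\Big)\le\tr\exp\Big(Y+\sum_i\log\E e^{X_i}\Big).
\]
\end{fact}

\section{Embedding M-matrices into Random Trees}

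In this section we prove Theorem~\ref{thm:tree}. Let $A$ be SDDM, and let $p=n^{-c}$ be the allowed failure probability.

\subsection{Setting up the Process}

Fix the parameters
\[
\ell=\lceil\ln(3n/p)\rceil,\qquad\delta=\frac1{400\ell},\qquad\beta=\delta^2,\qquad T=\frac{2\ell}{\delta^3},\qquad\gamma=13\beta T .
\]
Then $T=O(\log^4n)$ is an integer and $\beta T=800\ell^2$. Algorithm~\ref{alg:forest} describes the process. The set $U_t$ holds the occupied vertices. The clock $c_t$ measures how much $U_t$ should have shrunk so far.

\begin{algorithm}[ht]
\caption{\textsc{SampleForest}$(A)$.}\label{alg:forest}
\begin{algorithmic}[1]
\State Compute $r$ by Lemma~\ref{lem:res}. Set $U_0\gets[n]$, $c_0\gets0$, $t\gets0$.
\While{$U_t\ne\emptyset$ and $c_t<2\ell$}
\State Compute $B$ for $U=U_t$ by Theorem~\ref{thm:sz}, and let $w$ be its edge weights.
\State $\tau_v\gets\sum_uw_{uv}\,r(u,v)$ for all $v\in U_t$
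\State $F\gets\{v\in U_t:\tau_v\le2+5\beta\}$
\State \textbf{if} $|F|<\delta|U_t|$ \textbf{then} $F\gets\{v\in U_t:\tau_v\le2+5\beta+6\delta\}$
\State $\sigma_t(v)\gets v$ for all $v\in U_t$
\For{each $v\in F$, independently with probability $\beta$}
\State $\sigma_t(v)\gets u$, where $u$ is drawn with probability $w_{uv}/B_{vv}$\Comment{$v$ moves.}
\EndFor
\State $U_{t+1}\gets\sigma_t(U_t)\setminus\{0\}$, \quad $c_{t+1}\gets c_t+\beta|F|/|U_t|$, \quad $t\gets t+1$
\EndWhile
\State \Return the forest matrix $N$ in \eqref{eq:N}
\end{algorithmic}
\end{algorithm}

Let $t^*$ be the number of rounds executed. The forest has a node $(t,v)$ for each $t<t^*$ and $v\in U_t$. The parent of this node is $(t+1,\sigma_t(v))$ if that is a node, and otherwise $(t,v)$ is a root. The leaves are the nodes $(0,i)$, which we identify with $[n]$. Thus the set $S_{t,v}$ of leaves below $(t,v)$ consists of the particles that are at $v$ at time $t$. Recalling that $r(v,v)=0$, we put
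\begin{equation}\label{eq:N}
N_0=\sum_{t<t^*}\sum_{v\in U_t}r(v,\sigma_t(v))\,1_{S_{t,v}}1_{S_{t,v}}^\top,\qquad N=\gamma N_0+\diag(A)^{-1}.
\end{equation}
The last term only serves to make the leaf weights positive.

For now we assume that $r$ and all the matrices $B$ satisfy their guarantees. We remove this assumption at the end of the section.

\subsection{Analysis of One Round}

Fix a round, condition on $r$, $U=U_t$ and $B$, and write $\sigma=\sigma_t$, $U'=U_{t+1}$ and $q=|F|/|U|$. Equation~\eqref{eq:key} suggests that the energy grows at a rate proportional to $\max_{v\in F}\tau_v-2$, whereas $U$ shrinks at a rate proportional to $q$. The rule for choosing $F$ makes the first rate much smaller than the second.

\begin{lem}[choice of the moving set]\label{lem:F}
We have $q\ge\delta$, and $\tau_v\le2+17\delta q\le3$ for every $v\in F$.
\end{lem}

\begin{proof}
Let $\bar\tau=2+5\beta$. Every edge has at most two endpoints in $U$, so
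\[
\sum_{v\in U}\tau_v\le2(1+\beta)\sum_{\{u,v\}}w_{uv}R(u,v)=2(1+\beta)\tr(BA_U^{-1})\le2(1+\beta)^2|U|\le\bar\tau|U|.
\]
If the first choice of $F$ is kept, then $q\ge\delta$ and $\tau_v\le\bar\tau$ on $F$. Otherwise fewer than $\delta|U|$ vertices have $\tau_v\le\bar\tau$, and therefore
\[
\sum_v(\tau_v-\bar\tau)_+\le\sum_v(\bar\tau-\tau_v)_+\le3\delta|U|.
\]
So at most half of the vertices have $\tau_v>\bar\tau+6\delta$. In this case $q\ge1/2$, and $\tau_v\le\bar\tau+12\delta q$ on $F$. In both cases $5\beta=5\delta^2\le5\delta q$, which gives the claim.
\end{proof}

For $v\in U$ define $\xi_v=e_v-e_{\sigma(v)}$. Let $X_v=\xi_v\xi_v^\top/r(v,\sigma(v))$ if $v$ moves, and $X_v=0$ otherwise.

\begin{lem}[one round]\label{lem:round}
Let $d$ be a fixed vector supported on $U$, and let $d'=\sum_{v\in U}d_ve_{\sigma(v)}$. Then:
\begin{enumerate}
\item[(a)] $\E|U'|\le(1-\beta q/2)\,|U|$;
\item[(b)] $\E\|d'\|_G^2\le(1+112\,\delta\beta q)\,\|d\|_G^2$;
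\item[(c)] $\E\sum_vr(v,\sigma(v))\,d_v^2\le12\beta\,\|d\|_G^2$;
\item[(d)] $0\preceq X_v\preceq A$ for every $v$, and $\sum_v\E X_v\preceq6\beta A$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Call $v$ \emph{absorbed} if it moves to the ground or to a vertex that does not move. The set $U'$ is covered by the images of the vertices that are not absorbed. By independence, each $v\in F$ is absorbed with probability at least $\beta(1-\beta)\ge\beta/2$.

(b) Let $y_v=d_v/B_{vv}$ for $v\in F$, let $y_v=0$ elsewhere, and put
\[
Q=\sum_{v\in F}\frac{d_v^2}{B_{vv}}=d^\top y=y^\top\diag(B)\,y .
\]
By Fact~\ref{fact:basic}, $\|y\|_{A_U}^2\le2\|y\|_B^2\le4Q$. Also $Q\le\|d\|_G\|y\|_{A_U}$ by Cauchy--Schwarz. Together these give
\begin{equation}\label{eq:Q}
Q\le4\|d\|_G^2\qquad\text{and}\qquad\|y\|_{A_U}\le4\|d\|_G .
\end{equation}
We have $d'=d-\sum_vd_v\xi_v$, where the $\xi_v$ are independent and vanish outside $F$. For $v\in F$,
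\[
\E\xi_v=\beta Be_v/B_{vv}\qquad\text{and}\qquad\E\|\xi_v\|_G^2\le\beta\tau_v/B_{vv}.
\]
Splitting the second moment into the squared mean and the variance, and using Lemma~\ref{lem:F}, we get
\begin{equation}\label{eq:var}
\E\|d'\|_G^2\le\|d-\beta By\|_G^2+\beta(2+17\delta q)\,Q .
\end{equation}
The guarantee on $B$ and \eqref{eq:Q} give $\|(B-A_U)y\|_G\le\beta\|y\|_{A_U}\le4\beta\|d\|_G$. Since $d^\top GA_Uy=Q$ and $\|A_Uy\|_G=\|y\|_{A_U}$, it follows that
\[
d^\top GBy\ge Q-4\beta\|d\|_G^2\qquad\text{and}\qquad\|By\|_G\le6\|d\|_G .
\]
Hence $\|d-\beta By\|_G^2\le(1+44\beta^2)\|d\|_G^2-2\beta Q$. The term $-2\beta Q$ cancels the term $2\beta Q$ in \eqref{eq:var}. Using \eqref{eq:Q} and $\beta\le\delta q$, what remains is at most $(1+44\,\delta\beta q+68\,\delta\beta q)\|d\|_G^2$.

(c) The expectation equals $\beta\sum_{v\in F}\tau_vd_v^2/B_{vv}\le3\beta Q$. Now apply \eqref{eq:Q}.

(d) Every vector $\xi$ satisfies $\xi\xi^\top\preceq\|\xi\|_G^2A$. As $r\ge R$, this gives $X_v\preceq A$. Next, for $v\in U$ and $u\in(U\cup\{0\})\setminus\{v\}$, Cauchy--Schwarz gives
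\[
1=\big(e_v^\top(e_v-e_u)\big)^2\le(A_U)_{vv}\,R(u,v)\le2B_{vv}\,r(u,v).
\]
Therefore
\[
\sum_v\E X_v\preceq2\beta\sum_{v\in F}\sum_uw_{uv}(e_v-e_u)(e_v-e_u)^\top\preceq4\beta B\preceq6\beta A.\qedhere
\]
\end{proof}

\subsection{Analysis of the Whole Process}

Each round advances the clock by at least $\beta\delta=\delta^3$ and by at most $1$. Hence $t^*\le T$ and $c_{t^*}\le3\ell$. We keep all quantities frozen after time $t^*$. Note that the increment of the clock in a round is determined before the moves of that round are drawn.

\begin{lem}[termination]\label{lem:term}
$\Pr[U_{t^*}\ne\emptyset]\le p/3$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:round}(a), $|U_t|e^{c_t/2}$ is a supermartingale with initial value $n$. If $U_{t^*}\ne\emptyset$, then $c_{t^*}\ge2\ell$ and its final value is at least $e^\ell$. By Markov's inequality this has probability at most $ne^{-\ell}\le p/3$.
\end{proof}

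\begin{lem}[upper bound]\label{lem:upper}
$\E N\preceq\alpha G$ for $\alpha=36\beta T\gamma+2=O(\log^4n)$.
\end{lem}

\begin{proof}
Fix $d\in\R^n$, and let $d^{(t)}=\sum_{v\in U_t}d(S_{t,v})\,e_v$ be the vector of charges at time $t$. Then $d^{(0)}=d$, and $d^{(t+1)}$ arises from $d^{(t)}$ as $d'$ arises from $d$ in Lemma~\ref{lem:round}. By part (b) of that lemma, $\|d^{(t)}\|_G^2\,e^{-112\delta c_t}$ is a supermartingale. Since $112\,\delta c_t\le336\,\delta\ell<1$, we get $\E\|d^{(t)}\|_G^2\le3\|d\|_G^2$ for all $t$. By part (c),
\[
\E\,d^\top N_0d=\E\sum_{t<t^*}\sum_{v\in U_t}r(v,\sigma_t(v))\,\big(d^{(t)}_v\big)^2\le\sum_{t<T}12\beta\,\E\|d^{(t)}\|_G^2\le36\beta T\|d\|_G^2 .
\]
Finally, $A\preceq2\diag(A)$ implies $\diag(A)^{-1}\preceq2G$.
\end{proof}

Write $\xi_{t,v}$ and $X_{t,v}$ for the vectors and matrices of round $t$, and let $H=\sum_{t,v}X_{t,v}$.

\begin{lem}[lower bound]\label{lem:lower}
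With probability at least $1-p/3$ we have $H\preceq\gamma A$. If this holds and $U_{t^*}=\emptyset$, then $N\succeq G$.
\end{lem}

\begin{proof}
Put $\hat X_{t,v}=A^{-1/2}X_{t,v}A^{-1/2}$, and condition on everything that precedes the moves of round $t$. The matrices $\hat X_{t,v}$ of that round are then independent, and lie between $0$ and $I$. So $\E e^{\hat X_{t,v}}\preceq I+2\E\hat X_{t,v}$, and operator monotonicity of the logarithm gives $\log\E e^{\hat X_{t,v}}\preceq2\E\hat X_{t,v}$. By Lemma~\ref{lem:round}(d), these logarithms sum to at most $12\beta I$. Applying Fact~\ref{fact:lieb} once for each round, we obtain
\[
\E\tr\exp\big(A^{-1/2}HA^{-1/2}\big)\le ne^{12\beta T}.
\]
Since $\gamma\ge12\beta T+\ell$, Markov's inequality gives $\Pr[H\not\preceq\gamma A]\le ne^{-\ell}\le p/3$.

Now suppose that every particle reaches the ground. The vectors $\xi_{t,v}$ along the trajectory of particle $i$ sum to $e_i$, so every $d\in\R^n$ satisfies $d=\sum_{t,v}d(S_{t,v})\,\xi_{t,v}$. By Cauchy--Schwarz, for every $y$,
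\[
(d^\top y)^2\le(d^\top N_0d)\,(y^\top Hy)\le\gamma\,(d^\top N_0d)\,\|y\|_A^2 .
\]
Taking $y=Gd$ gives $\|d\|_G^2\le\gamma\,d^\top N_0d\le d^\top Nd$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Couple the algorithm with an ideal process, in which any $r$ or $B$ that violates its guarantee is replaced by the exact $R$ or $A_U$. Lemmas~\ref{lem:term}--\ref{lem:lower} apply to the ideal process. Let $\cE$ be the event that no replacement occurs, $U_{t^*}=\emptyset$ and $H\preceq\gamma A$. There are at most $T+1$ calls to subroutines, and we make their total failure probability at most $p/3$. Then $\Pr[\cE]\ge1-p$. On $\cE$ the two processes return the same matrix, so $N\succeq G$ on $\cE$, and
\[
\E[N\ind_\cE]\preceq\E N_{\rm ideal}\preceq\alpha G .
\]
The actual algorithm is stopped after $T$ rounds, and returns $\diag(A)^{-1}$ if it meets an undefined operation. Neither happens on $\cE$ before it terminates normally.

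Each round computes $B$ from the original matrix $A$, evaluates $r$ on the $\tO(m)$ edges of $B$, and samples neighbors using prefix sums. This takes $\tO(m)$ work and $\tO(1)$ depth. The number of rounds, and hence the height of the forest, is at most $T$.
\end{proof}

\section{M-matrix Quadratic Optimization}

We first implement \textsc{ForestSolve}. We then analyze Algorithm~\ref{alg:epoch}, and finally remove the assumption that $A$ is SDDM.

\subsection{Solving the Problem on a Forest}

\begin{lem}\label{lem:dp}
Given a forest matrix $N$ of height $\tO(1)$ and a vector $a$, a pair $(x,s)$ satisfying \eqref{eq:pair} can be computed in $\tO(k)$ work and $\tO(1)$ depth.
\end{lem}

\begin{proof}
Going from the leaves to the roots, we attach to each node $z$ a continuous, non-decreasing, piecewise linear function $\varphi_z:\R\to\R$. For a leaf $i$, let $\prox_i(u)$ be the minimizer of $\rho_ih_i(x)+\frac12(x-u)^2$, and put
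\[
\varphi_i(t)=\big(a_i+t-\prox_i(a_i+t)\big)/\rho_i .
\]
The map $\prox_i$ is $1$-Lipschitz and piecewise linear, with a constant number of pieces for each piece of $h_i$. So $\varphi_i$ has the stated properties. For an internal node $z$, let $\psi_z$ be the sum of the functions of its children. Then $\mathrm{id}+\rho_z\psi_z$ is an increasing bijection of $\R$, and we put
\[
\varphi_z=\psi_z\circ(\mathrm{id}+\rho_z\psi_z)^{-1}.
\]

Next we go from the roots to the leaves. Set $t_z=0$ at each root, and $t_{z'}=(\mathrm{id}+\rho_z\psi_z)^{-1}(t_z)$ for each child $z'$ of a node $z$. At the leaves, output $s_i=-\varphi_i(t_i)$ and $x_i=\prox_i(a_i+t_i)$.

By the definition of $\prox_i$, we have $-s_i\in\partial h_i(x_i)$ and $x_i=a_i+t_i+\rho_is_i$. Induction from the leaves shows that $s(S_z)=-\varphi_z(t_z)$ for every $z$. Consequently each child $z'$ of $z$ has
\[
t_{z'}=t_z-\rho_z\psi_z(t_{z'})=t_z+\rho_z\,s(S_z).
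\]
Summing along the path from the root to $i$ gives $t_i+\rho_is_i=(Ns)_i$, which proves \eqref{eq:pair}.

We store each function by its sorted breakpoints, values and slopes. The sum $\psi_z$ is found by sorting the breakpoints of the children and taking prefix sums. Passing to $\varphi_z$ moves each breakpoint $t$ to $t+\rho_z\psi_z(t)$, and creates no new ones. So the functions on each level have total size $O(k)$, and each level takes $\tO(k)$ work and $\tO(1)$ depth.
\end{proof}

Multiplying a vector by $N$ also takes one pass up and one pass down the forest.

\subsection{Progress in One Epoch}\label{sec:epoch}

Let $A$ be SDDM. We move the current point $x_0$ to the origin, by replacing $h(x)$ with $h(x_0+x)-h(x_0)+x_0^\top Ax$. This preserves the form of the problem, and makes $h(0)=f(0)=0$. Let $x^*$ be the minimizer of $f$, and let $\Delta=-f(x^*)$ be the current error. Define
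\[
g(s)=\sup_x\big(-s^\top x-h(x)\big)\ge0\qquad\text{and}\qquad D(s)=\tfrac12\|s\|_G^2+g(s).
\]
If $-s\in\partial h(x)$, then $g(s)=-s^\top x-h(x)$ and $-x\in\partial g(s)$. This applies to $x^*$ and $s^*=Ax^*$. It follows that $s^*$ minimizes $D$, and that
\begin{equation}\label{eq:dual}
D(s^*)=\Delta,\qquad\tfrac12\|s-s^*\|_G^2\le D(s)-\Delta,\qquad\tfrac12\|s\|_G^2\le D(s).
\end{equation}

We run \textsc{SampleForest} and the Laplacian solver with failure probability $n^{-2}$. With $\alpha\ge1$ as in Theorem~\ref{thm:tree}, we set
\[
\theta=\frac1{1+\alpha},\qquad\Lambda=4\alpha n^2,\qquad\zeta^2=\frac\theta{80\Lambda n^2},\qquad J=1+\Big\lceil\frac2\theta\ln(32\alpha\Lambda n^2)\Big\rceil=O(\alpha\log n).
\]

Consider an iteration of Algorithm~\ref{alg:epoch} that starts from $(s,y)$. The pair $(x',s')$ returned by \textsc{ForestSolve} satisfies $x'=y+N(s'-s)$ and $-x'\in\partial g(s')$. Hence $s'$ minimizes
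\[
\Psi(u)=y^\top(u-s)+\tfrac12\|u-s\|_N^2+g(u).
\]

\begin{lem}[expected progress]\label{lem:step}
Fix $s$ and $y$ with $D(s)<\infty$ and $\|y-Gs\|_A\le\zeta\|s\|_G$, and then sample $N$. Then
\[
\E\big[(D(s')-\Delta)\,\ind_\cE\big]\le(1-\theta)\,(D(s)-\Delta)+\zeta^2D(s).
\]
If instead $s=y=0$, where $D(0)$ may be infinite, the left side is at most $\alpha\Delta$.
\end{lem}

\begin{proof}
Let $u=s+\theta(s^*-s)$, which does not depend on $N$. Strong convexity of $\Psi$ gives $\Psi(s')\le\Psi(u)-\frac12\|u-s'\|_N^2$. On $\cE$ we have $N\succeq G$, and therefore
\begin{align*}
D(s')&\le\tfrac12\|s\|_G^2+\Psi(s')+(Gs-y)^\top(s'-s)\\
&\le\tfrac12\|s\|_G^2+(Gs)^\top(u-s)+g(u)+\tfrac12\|u-s\|_N^2+(y-Gs)^\top(u-s')-\tfrac12\|u-s'\|_G^2\\
&\le D(u)+\tfrac12\|u-s\|_N^2+\tfrac12\|y-Gs\|_A^2 .
\end{align*}
The last term is at most $\zeta^2D(s)$ by \eqref{eq:dual}. By Theorem~\ref{thm:tree},
\[
\E\big[\tfrac12\|u-s\|_N^2\,\ind_\cE\big]\le\tfrac12\alpha\theta^2\|s-s^*\|_G^2 .
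\]
Strong convexity of $D$ gives
\[
0\le D(u)-\Delta\le(1-\theta)(D(s)-\Delta)-\tfrac12\theta(1-\theta)\|s-s^*\|_G^2 .
\]
Since $\alpha\theta^2=\theta(1-\theta)$, the first claim follows.

If $s=y=0$, then on $\cE$ we have $D(s')\le\Psi(s')\le\Psi(s^*)=\frac12\|s^*\|_N^2+g(s^*)$. As $g\ge0$, the expectation of this quantity times $\ind_\cE$ is at most $\alpha D(s^*)=\alpha\Delta$.
\end{proof}

\begin{lem}[one epoch]\label{lem:epoch}
The output $x$ of Algorithm~\ref{alg:epoch} always satisfies $f(x)-f^*\le\Delta$. With probability at least $1-1/n$ it satisfies $f(x)-f^*\le\Delta/n$.
\end{lem}

\begin{proof}
The first claim holds by the last line of the algorithm, so we may assume $\Delta>0$. Let $(s_j,y_j)$ be the state after $j$ iterations. Let $\cG_j$ be the event that, in each of these iterations, $\cE$ holds and the Laplacian solve is accurate. Put $\eta_j=\E[(D(s_j)-\Delta)\ind_{\cG_j}]$. By Lemma~\ref{lem:step} and $\zeta^2\le\theta/2$,
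\[
\eta_1\le\alpha\Delta,\qquad\eta_{j+1}\le(1-\theta/2)\,\eta_j+\zeta^2\Delta .
\]
Hence $\eta_J\le(\alpha e^{-\theta(J-1)/2}+2\zeta^2/\theta)\Delta$. Write $y=y_J$. On $\cG_J$, equation \eqref{eq:dual} gives
\[
\|y-x^*\|_A^2\le2\|y-Gs_J\|_A^2+2\|s_J-s^*\|_G^2\le8(D(s_J)-\Delta)+4\zeta^2\Delta .
\]
By the choice of $J$ and $\zeta$,
\begin{equation}\label{eq:close}
\E\big[\|y-x^*\|_A^2\,\ind_{\cG_J}\big]\le\Big(8\alpha e^{-\theta(J-1)/2}+\frac{20\zeta^2}\theta\Big)\Delta\le\frac\Delta{2\Lambda n^2}.
\end{equation}

The point $y$ need not be feasible, and the last forest $N=\Lambda\bar N$ repairs this. Since $\E[\tr(AN)\ind_\cE]\le\alpha n$, we have $G\preceq N\preceq\Lambda G$ except with probability $n^{-2}+1/(4n)$. In that case $A\preceq\bar N^{-1}\preceq\Lambda A$. By \eqref{eq:pair}, the point $x$ returned by the last call to \textsc{ForestSolve} satisfies $-Ay-\bar N^{-1}(x-y)\in\partial h(x)$. So it minimizes
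\[
\Phi(u)=\tfrac12\|y\|_A^2+(Ay)^\top(u-y)+\tfrac12\|u-y\|_{\bar N^{-1}}^2+h(u),
\]
and therefore
\[
f(x)\le\Phi(x)\le\Phi(x^*)\le f^*+\tfrac\Lambda2\|y-x^*\|_A^2 .
\]
By \eqref{eq:close} and Markov's inequality, the probability that $\cG_J$ holds and the last term exceeds $\Delta/n$ is at most $1/(4n)$. The total failure probability is at most $(2J+1)n^{-2}+1/(2n)\le1/n$.
\end{proof}

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorems~\ref{thm:qo} and \ref{thm:so}]
Suppose first that $A$ is SDDM. We run epochs repeatedly, starting each from the output of the previous one. By Lemma~\ref{lem:epoch}, each epoch multiplies the expected error by at most $2/n$. After $j$ epochs, the error exceeds $\eps(f(x_0)-f^*)$ with probability at most $(2/n)^j/\eps$. So $j=O(\log(n/\eps)/\log n)$ epochs suffice, and they contain $O(\log^4n\cdot\log(n/\eps))$ iterations. Since $\log(1/\zeta)=O(\log n)$, each iteration takes $\tO(m+k)$ work and $\tO(1)$ depth, by Theorem~\ref{thm:tree}, Theorem~\ref{thm:sz} and Lemma~\ref{lem:dp}.

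If $A$ is any symmetric M-matrix, we take $v$ from Lemma~\ref{lem:scale} and substitute $x=\diag(v)x'$. The matrix becomes SDDM, and $h$ keeps its form.

Finally, let $A$ be admissible. We use Gremban's double cover \cite{Gre96}. Write $A=P+A_+$, where $A_+$ holds the positive off-diagonal entries, so that $C=P-A_+$ is an M-matrix. The matrix $A$ is positive definite, because $x^\top Ax\ge|x|^\top C|x|$. Define
\[
\hat A=\begin{pmatrix}P&-A_+\\-A_+&P\end{pmatrix},\qquad\hat f(x,x')=\tfrac12\|(x,x')\|_{\hat A}^2+h(x)+h(-x').
\]
The matrix $\hat A$ acts as $C$ on the vectors $(x,x)$, and as $A$ on the vectors $(x,-x)$. So it is an M-matrix. If $v>0$ and $Cv\ge0$, then scaling by $(v,v)$ makes $\hat A$ an SDDM matrix. We obtain $v$ by applying Lemma~\ref{lem:scale} to $C$, or take $v=1$ if $A$ is diagonally dominant.

The function $\hat f$ is convex and invariant under $(x,x')\mapsto(-x',-x)$, and $\hat f(x,-x)=2f(x)$. Hence $2f(\frac{x-x'}2)\le\hat f(x,x')$ and $\min\hat f=2f^*$. It therefore suffices to minimize $\hat f$ starting from $(x_0,-x_0)$, and to return $\frac{x-x'}2$.
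\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:flow}]
Let $f(x)=\frac12x^\top Lx-b^\top x$. Subtracting a positive multiple of $1$ does not increase $f$, so we may restrict to $\min_ix_i=0$. For such $x$, Cauchy--Schwarz along a path gives $\|x\|_2^2\le(n^2/w_{\min})\,x^\top Lx$, where $w_{\min}$ is the least edge weight. In particular a minimizer $x^*$ of this form exists. Optimality under scaling gives $x^{*\top}Lx^*=2|f^*|$.

Replacing $L$ by the SDDM matrix $L+\frac{\eps w_{\min}}{2n^2}I$ can only increase the objective, and increases it at $x^*$ by at most $\frac\eps2|f^*|$. Now apply Theorem~\ref{thm:qo} with accuracy $\eps/2$. Its bounds do not depend on the size of the perturbation.
\end{proof}

\subsection{General Convex Costs}\label{sec:ext}

Piecewise linear approximation, in the spirit of \cite{HS90,CPW21}, removes the restriction to piecewise quadratic costs.

\begin{cor}\label{cor:convex}
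Let $A$ be admissible, with entries at most $W\ge2$ in absolute value. Let each $h_i$ be convex and $W$-Lipschitz on a given interval $[l_i,u_i]\subseteq[-W,W]$, infinite outside it, and given by an evaluation oracle. With high probability, $f$ can be minimized to additive error $\eps$ in $m\cdot\polylog(n\kappa W/\eps)$ work and $\polylog(n\kappa W/\eps)$ depth.
\end{cor}

\begin{proof}
Choose $j^*=O(\log(nW/\eps))$ so that $\nu=2nW^22^{-j^*}\le\eps/4$. Given a feasible $x$, let $\hat h_i\ge h_i$ interpolate $h_i$ linearly between the points
\[
x_i,\qquad x_i+2^{-j}(l_i-x_i),\qquad x_i+2^{-j}(u_i-x_i)\qquad(0\le j\le j^*).
\]
Let $\hat f\ge f$ be the corresponding objective, so that $\hat f(x)=f(x)$. We claim that the point $\bar x=(x+x^*)/2$ satisfies
\[
\hat h_i(\bar x_i)\le\tfrac12\big(h_i(x_i)+h_i(x_i^*)\big)+\nu/n .
\]
If $|x_i^*-x_i|\le2W2^{-j^*}$, this follows from the Lipschitz bound. Otherwise some interpolation point $t$ lies between $\bar x_i$ and $x_i^*$. Then $\hat h_i(\bar x_i)$ lies below the chord of $h_i$ from $x_i$ to $t$, which in turn lies below the chord from $x_i$ to $x_i^*$.

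Hence $\min\hat f\le\frac12(f(x)+f^*)+\nu$. Theorem~\ref{thm:so}, applied to $\hat f$ with accuracy $1/2$, returns $x'$ with
\[
f(x')-f^*-2\nu\le\tfrac34\big(f(x)-f^*-2\nu\big).
\]
We keep the better of $x$ and $x'$, so a failed call does no harm. The initial error is polynomial in $nW$. By a Chernoff bound, $O(\log(nW/\eps))$ calls suffice with high probability.
\end{proof}

Matrix scaling is the case $h_i(x)=-\ln x$, restricted to a box containing the solution. So the two problems of \cite{Vla25} are instances of a single one. We claim no improvement over \cite{LST26} for scaling.

\section{A Lower Bound for Following the Central Path}

We now prove Theorem~\ref{thm:lb}. Counting the segments of curves near the central path is the approach of \cite{ABGJ18,ADLNV22}. Copying a constraint many times to increase its weight in the barrier is familiar from \cite{DNT08}. For linear programs, a lower bound with the same exponent was proved by Todd and Ye \cite{TY96}.

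In our instance, many identical variables push up the value of one central variable. As that value falls, it switches off $K$ other variables one after another, and each switch forces the curve to turn.

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Let $K=\lfloor(n/(1152\,\Gamma))^{1/3}\rfloor\ge1$, and let $n'=n-K-1\ge n/2$. The variables are $x=(w,y,z)\in\R\times\R^K\times\R^{n'}$. Define $A$ by
\[
x^\top Ax=w^2+\sum_{i=1}^K\Big(y_i-\frac w{\sqrt K}\Big)^2+\sum_{j=1}^{n'}\Big(z_j-\frac w{\sqrt{n'}}\Big)^2 .
\]
This is an M-matrix whose graph is a star, and its eigenvalues are $1$ and $2\pm\sqrt3$. So $m<3n$ and $\kappa<14$. Let $b$ equal $-c_i$ in the coordinate $y_i$, where $c_i=K+i-\frac12$, and let it be zero elsewhere. With $\omega=w/\sqrt K$, the slacks are
\[
s_w=3w-\frac{\sum_iy_i}{\sqrt K}-\frac{\sum_jz_j}{\sqrt{n'}},\qquad s_{y_i}=y_i-\omega+c_i,\qquad s_{z_j}=z_j-\frac w{\sqrt{n'}} .
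\]

Let $x\in\cN_\Gamma$, and let $\mu=\min_ix_is_i$. Then $z_j^2>z_js_{z_j}\ge\mu$ for every $j$, so $s_w>0$ implies $3w>\sqrt{n'\mu}$. Therefore
\begin{equation}\label{eq:prod}
\max_ix_is_i<\frac{9\Gamma w^2}{n'}\le\frac{18\,\Gamma K\omega^2}n .
\end{equation}
In the other direction, $x^\top s=x^\top Ax+c^\top y\ge K\omega^2$. We draw two conclusions.
\begin{itemize}
\item If $\omega\le2K$, then every product $x_is_i$ is less than $72\,\Gamma K^3/n\le1/16$. In particular the gap is less than $n$, so the curve starts with $\omega>2K$.
\item We have $K^3\ge n/(9216\,\Gamma)$, so the curve ends with $K\omega^2\le K^3$, that is, with $\omega\le K$.
\end{itemize}

Fix $i\in[K]$, and suppose that no vertex of the curve has $\omega\in(c_i-\frac12,c_i+\frac12)$. This interval lies in $[K,2K]$, so a single segment contains both a point with $\omega=c_i+\frac12$ and a point with $\omega=c_i-\frac12$. Recall that $y_i-s_{y_i}=\omega-c_i$, and that $y_i$ and $s_{y_i}$ are positive. Thus $y_i>\frac12$ at the first point, and $s_{y_i}>\frac12$ at the second. Both quantities are affine along the segment. At the midpoint of the two points we therefore have $y_is_{y_i}>1/16$ and $\omega\le2K$, a contradiction.

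So each of these $K$ disjoint intervals contains the value of $\omega$ at some interior vertex, and the curve has at least $K+1$ segments.
\end{proof}

To apply the theorem to the IPM of \cite{Vla25}, note that its consecutive central points $x$ and $x'$, with parameters $\mu$ and $\mu'$, agree within a factor of $2$ in every coordinate. At the point $\bar x=(1-\lambda)x+\lambda x'$, the $i$-th product is
\[
(1-\lambda)\mu\,\frac{\bar x_i}{x_i}+\lambda\mu'\,\frac{\bar x_i}{x_i'},
\]
which is within a factor of $2$ of $(1-\lambda)\mu+\lambda\mu'$. So the polygon through these central points lies in $\cN_4$.

The instance itself is easy, since its optimum is $x=0$. The theorem is a statement about the central path, and it says nothing about methods that leave $\cN_\Gamma$.

\section{Discussion and Outlook}

For M-matrix quadratic optimization, following the central path costs $n^{1/3}$ steps up to logarithmic factors, while the problem itself has polylogarithmic depth. We leave the following questions open.
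\begin{itemize}
\item \textbf{The best distortion.} Can $\alpha$ in Theorem~\ref{thm:tree} be reduced to $O(\log n)$, as for metrics \cite{FRT04}? Our bound is $O((\beta T)^2)$, and $\beta T$ is of order $\log^2n$ because some rounds may move only a small fraction of the vertices.
\item \textbf{A practical sampler.} We have not optimized the constants or the logarithmic factors in the sampler, which are large, and we have not analyzed bit complexity. Can one avoid computing a new Schur complement in each round?
\item \textbf{One-sided neighborhoods.} Theorem~\ref{thm:lb} uses both an upper and a lower bound on the products $x_is_i$. Can an IPM that enforces only the lower bound solve \texttt{QO} in polylogarithmically many steps?
\item \textbf{Nonsymmetric M-matrices.} The complementarity problem $x\ge0$, $Ax\ge b$, $x^\top(Ax-b)=0$ makes sense without symmetry, but our energy argument does not. What is its parallel complexity?
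\end{itemize}

\appendix

\section{Deferred Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:res}]
Write $A=C^\top C$, where $C$ has one row $\sqrt{w_{uv}}\,(e_v-e_u)^\top$ for each edge. There are $m'\le\min\{m,n^2\}$ rows, and $R(u,v)=\|CG(e_u-e_v)\|_2^2$. Let $\Pi$ be a $j\times m'$ matrix of independent random entries $\pm1/\sqrt j$, where $j=O(\beta^{-2}\log n)$, and put $Z=\Pi CG$. By the Johnson--Lindenstrauss lemma \cite{Ach03}, with high probability $\|Z(e_u-e_v)\|_2$ is within a factor $1\pm\beta/20$ of $\sqrt{R(u,v)}$ for all pairs.

The rows of $Z$ are $z_i=GC^\top\pi_i$, where $\pi_i$ are the rows of $\Pi$. Since $CGC^\top$ is a projection, $\sum_i\|z_i\|_A^2\le\sum_i\|\pi_i\|_2^2\le n^2$. Compute each row by Theorem~\ref{thm:sz} with accuracy $\beta/(20n)$, and call the result $\tilde Z$. By Cauchy--Schwarz,
\[
\|(\tilde Z-Z)(e_u-e_v)\|_2^2\le\sum_i\|\tilde z_i-z_i\|_A^2\,R(u,v)\le(\beta/20)^2R(u,v).
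\]
So $r(u,v)=\|\tilde Z(e_u-e_v)\|_2^2/(1-\beta/10)^2$ has the required properties.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:scale}]
Let $\lambda\le\sqrt n\,\lambda_{\max}(A)$ be the largest absolute row sum of $A$, and let $A_j=A+2^{-j}\lambda I$. Then $A_0$ is SDDM, and $A_{j+1}\preceq A_j\preceq2A_{j+1}$. Suppose we know a diagonal scaling that makes $A_j$ SDDM, so that Theorem~\ref{thm:sz} solves systems in $A_j$. We use it to solve $A_{j+1}v=1$ approximately.

Starting from $v=0$, repeatedly add to $v$ an approximation of $A_j^{-1}(1-A_{j+1}v)$ with accuracy $1/4$. Let $e=A_{j+1}^{-1}1-v$ be the current error. An exact step would multiply $\|e\|_{A_{j+1}}$ by at most $1/2$, and the inaccuracy adds at most
\[
\tfrac14\|A_{j+1}e\|_{A_j^{-1}}\le\tfrac14\|e\|_{A_{j+1}}.
\]
So a successful step multiplies the error by at most $3/4$. We discard any step that increases $\frac12v^\top A_{j+1}v-1^\top v$, so a failed solve does no harm. As $A_{j+1}$ has condition number at most $\kappa$, after $O(\log(n\kappa))$ successful steps we have $\|A_{j+1}v-1\|_\infty\le1/2$, and we end the stage. Then $v>0$ by Fact~\ref{fact:basic}, and $v$ scales $A_{j+1}$ to an SDDM matrix.

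We stop as soon as $Av>0$ at the end of a stage. Since $\|v\|_2\le\frac32\sqrt n/\lambda_{\min}(A)$, every entry of $Av$ is at least $\frac12-2^{-j}n\kappa$. So there are $O(\log(n\kappa))$ stages. By a Chernoff bound, the total number of solves is $O(\log^2(n\kappa))$ with high probability.
\end{proof}

\end{document}
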